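# The Bai–Yin theorem without independence, and a matrix Rosenthal inequality without logarithms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the sample covariance matrix attains the Bai–Yin rate under an $L_4$–$L_2$ condition on one-dimensional marginals, with the effective rank in place of the dimension. This endpoint was open even for isotropic vectors. More generally, we remove the logarithm from Tikhomirov's rate for every $p\in(2,4]$, and we show that bounded vectors attain the rate $\sqrt{d/n}$ for every $p>2$. These bounds follow from a Rosenthal inequality for sums of independent matrices with no logarithmic factors. We also find the exact limits of the extreme eigenvalues for isotropic vectors with arbitrarily dependent coordinates, assuming a thin shell and uniformly integrable fourth moments of the marginals.

## 1. Introduction

Let $X_1,\dots,X_n$ be independent copies of a random vector $X\in\mathbb R^d$, and put
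$$\Sigma=\mathbb EXX^\top,\qquad \hat\Sigma=\frac1n\sum_{i=1}^n X_iX_i^\top .$$
We write $\|\cdot\|$ for the Euclidean and operator norms, $|W|=(W^2)^{1/2}$, and $r(A)=\operatorname{tr}A/\|A\|$ for the effective rank of a nonzero $A\succeq0$. Except in Section 5, $C$ denotes absolute constants. The standard heavy-tailed assumption is
$$\|\langle X,v\rangle\|_{L_p}\le\kappa\,\|\langle X,v\rangle\|_{L_2}\qquad\text{for all }v. \tag{1}$$

### Previous results

**Rates.** Rudelson [14] showed that $n\asymp d\log d$ samples suffice to estimate $\Sigma$ when $X$ is isotropic ($\Sigma=I$) and $\|X\|=O(\sqrt d)$. Vershynin [20] conjectured that a moment condition removes the logarithm. After [2, 9, 13, 15], Tikhomirov [16] confirmed this for all $p>2$. For centered isotropic $X$ satisfying (1), and $n\ge2d$, he proved that with probability at least $1-1/d$,
$$\|\hat\Sigma-I\|\lesssim_{p,\kappa}\frac{\max_i\|X_i\|^2}{n}+\Big(\frac dn\Big)^{1-2/p}\log^4\frac nd+\sqrt{\frac dn}.$$
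He left open whether the remaining logarithm can be removed. For $p>4$, Abdalla and Zhivotovskiy [1] replaced $d$ by $r(\Sigma)$, and Jirak, Minsker, Shen and Wahl [10, Theorem 3.1] obtained a moment bound for the untruncated $\hat\Sigma$. The case $p=4$ is recorded in [1, Remark 1] as a well-known open problem, even for $\Sigma=I$.

**General sums.** Consider independent centered self-adjoint matrices $W_i$, with $V=\sum\mathbb EW_i^2$ and $M=\max\|W_i\|$. The Rosenthal inequality of [10] gives
$$\mathbb E\Big\|\sum W_i\Big\|\lesssim\sqrt{\|V\|\log (er(V))}+\log(er(V))\,\mathbb EM. \tag{2}$$
The Gaussian comparison theorems of Brailovskaya and van Handel [6] and of Tropp [19] can remove the first logarithm. They still pay $\log d$ times the size of a summand. That loss matters for heavy tails, where one summand can be as large as the whole sum.

**Exact edges.** Bai and Yin [4], and Yin, Bai and Krishnaiah [22], proved that the extreme eigenvalues of $\hat\Sigma$ tend to $(1\pm\sqrt y)^2$ when $d/n\to y<1$ and the coordinates are i.i.d. and standardized, with finite fourth moment. Extensions to dependent coordinates include those of Chafaï and Tikhomirov [7], who assume tail bounds on $\|PX\|^2-\operatorname{rank}P$ for all orthogonal projections $P$, and of Fan, Ma, Paquette and Wang [8], who assume strong concentration of all quadratic forms.

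### New results

**Theorem 1.** Assume (1) with $2<p\le4$, and let $r=r(\Sigma)$.

(a) For all $n$,
$$\mathbb E\|\hat\Sigma-\Sigma\|\le\frac{C}{p-2}\left(\kappa^2\|\Sigma\|\Big(\frac rn\Big)^{1-2/p}+\frac{\mathbb E\max_i\|X_i\|^2}{n}\right).$$

(b) If also $\|X\|^2\le B\operatorname{tr}\Sigma$ almost surely, then
$$\mathbb E\|\hat\Sigma-\Sigma\|\le C\|\Sigma\|\left(\kappa^{p/2}\sqrt{\frac{Br}{(p-2)n}}+\frac{Br}{(p-2)n}\right).$$

Part (a) with $p=4$ solves the endpoint problem. Part (b) shows that, for bounded vectors and every $p>2$, relative accuracy $\delta<1$ needs only $O(r/\delta^2)$ samples, as in the Gaussian case. For $p\le 4$ and $\Sigma=I$, the bound of [16] requires $d\,\delta^{-p/(p-2)}$ samples times logarithmic factors.

The second result identifies the exact constants. Let $X$ and $d$ depend on $n$, and consider the condition
$$\lim_{t\to\infty}\ \sup_n\ \sup_{\|v\|=1}\mathbb E\,\langle X,v\rangle^4\,\mathbf 1\{|\langle X,v\rangle|>t\}=0. \tag{UI}$$
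For $y>0$ put $\lambda_\pm=(1\pm\sqrt y)^2$ and
$$\phi(m)=\begin{cases}\lambda_+,& m\le y+\sqrt y,\\[2pt] m+\dfrac{m}{m-y},& m>y+\sqrt y.\end{cases}$$

**Theorem 2.** Suppose that $\Sigma=I$, $d/n\to y\in(0,\infty)$, (UI) holds, and $\|X\|^2/d\to1$ in probability. Let $m_n=\max_i\|X_i\|^2/n$.

(a) If $y<1$, then $\lambda_{\min}(\hat\Sigma)\to\lambda_-$ in probability.

(b) If $m_n$ is bounded in probability, then $\lambda_{\max}(\hat\Sigma)-\phi(m_n)\to0$ in probability.

(c) $\lambda_{\max}(\hat\Sigma)\to\lambda_+$ in probability if and only if $m_n\le y+\sqrt y+o_P(1)$.

The only quadratic form assumed to concentrate is $\|X\|^2$. The theorem contains the Bai–Yin theorem, with convergence in probability. It also gives the Bai–Yin limits for any vector of 6-wise independent uniform signs, since then $\|X\|^2=d$ and $\mathbb E\langle X,v\rangle^6\le15$ for unit $v$.

Condition (UI) cannot be weakened to bounded fourth moments. There are 4-wise independent uniform sign vectors supported on $O(d^2)$ points [3], and they satisfy $\mathbb E\langle X,v\rangle^4\le3$. Take $d/n\to6$. With probability bounded away from zero, two samples coincide, and then $\lambda_{\max}(\hat\Sigma)\ge 2d/n\to12>\lambda_+$.

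Theorem 1 comes from the following general inequality, in which the matrices may be real or complex.

**Theorem 3.** Let $W_1,\dots,W_n$ be independent self-adjoint random matrices of rank at most $L$, where $L\ge1$. Let $M=\max\|W_i\|$, take a positive $U\ge2\mathbb EM$, and put $\bar W_i=W_i\mathbf 1\{\|W_i\|\le U\}$. Let $V\succeq\sum\mathbb E\bar W_i^2$ be nonzero, and set $\sigma^2=\|V\|$, $r=r(V)$ and
$$\tau^2=\sup_{\|u\|=\|v\|=1}\sum_i\mathbb E\Big(|\langle\bar W_iu,v\rangle|^2+U^{-2}|\langle\bar W_i^2u,v\rangle|^2\Big).$$
Then for every $0<\varepsilon\le1$,
$$\mathbb E\Big\|\sum_i(W_i-\mathbb EW_i)\Big\|\le C\left(\frac{\sigma+(rL)^\varepsilon\sqrt L\,\tau}{\sqrt\varepsilon}+\frac U\varepsilon\right).$$

We always have $\tau^2\le2\sigma^2$, so for bounded rank the choice $\varepsilon=1/\log(er)$ recovers (2). Both logarithms disappear once $\tau\le r^{-\varepsilon}\sigma$ for some fixed $\varepsilon>0$.

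The coefficient $1/\varepsilon$ is of optimal order. To see this, take $m$ independent summands $\xi e_je_j^\top$ for each $j\le d$, where $\xi=\pm1$ with probability $d^{-1/m}$ each and $\xi=0$ otherwise. The sum has norm $m$ with probability at least $1-1/e$. For $U=2$ and $\varepsilon=1/(4m)$, both $\sigma$ and $r^\varepsilon\tau$ tend to zero as $d\to\infty$.

Under a condition like (1), no rank assumption is needed.

**Theorem 4.** Let $1<q\le2$, and let $W_i$ be independent self-adjoint random matrices. Suppose that for some nonzero $A\succeq0$,
$$\sum_i\mathbb E\langle|W_i|v,v\rangle^q\le\langle Av,v\rangle^q\qquad\text{for all }v.$$
Then
$$\mathbb E\Big\|\sum_i(W_i-\mathbb EW_i)\Big\|\le\frac C{(q-1)^2}\Big(\|A\|\,r(A)^{1-1/q}+\mathbb E\max_i\|W_i\|\Big).$$
For summands of rank at most one, $(q-1)^2$ can be replaced by $q-1$.

With $q=2$ and $A=\kappa^2\sqrt n\,\Sigma$, this also covers the truncated vectors for which the problem is posed in [1]. Higher moments follow from [11, Theorem 6.20]. In particular, [10, Theorem 3.1] holds at $p=4$, with no restriction on $n$.

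### Method

We add the summands one at a time and keep their sum below a barrier, following Batson, Spielman and Srivastava [5] and the randomized versions in [7, 15]. Our barrier is matrix valued. It is chosen so that the whole resolvent is a supermartingale in the semidefinite order, in the spirit of the method of characteristics [21].

The difficulty is to show that the next summand does not meet a large part of the resolvent. The arguments in [7, 15] condition on the past, and therefore need assumptions on all projections of $X$. We condition on the *next summand* instead. Its range is then a fixed subspace of small dimension, and the compression of the resolvent to that subspace is controlled by a martingale driven by the past. The rare summands for which this control fails are set aside and estimated separately.

## 2. Tools

We write $\mathbb E_{i-1}$ and $\mathbb P_{i-1}$ for conditioning on the first $i-1$ summands, and $\eta_i$ for independent random signs. Besides symmetrization and the Efron–Stein inequality, we use four known facts.

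**(F1)** Lieb–Thirring [12]. For $G,A\succeq0$ and an integer $k\ge1$, $\operatorname{tr}(G^{1/2}AG^{1/2})^k\le\operatorname{tr}G^kA^k$.

**(F2)** Matrix Freedman inequality in Bennett form [17, Theorem 3.1]. Let $\xi_i$ be self-adjoint martingale differences of dimension at most $L$, with $\|\xi_i\|\le b$ and $\|\sum\mathbb E_{i-1}\xi_i^2\|\le\nu$ almost surely. Then for $t>0$,
$$\mathbb P\Big(\lambda_{\max}\Big(\sum\xi_i\Big)\ge t\Big)\le L\Big(\frac{e\nu}{bt}\Big)^{t/b}.$$

**(F3)** Hoffmann-Jørgensen [11, Proposition 6.8]. If $S$ is a sum of independent symmetrically distributed matrices of norm at most $U$, and $\mathbb P(\|S\|>t)\le1/24$, then $\mathbb E\|S\|\le6U+6t$.

**(F4)** Subadditivity of matrix cumulants [18, Lemma 3.4]. For independent bounded self-adjoint $Z_i$, $\mathbb E\operatorname{tr}e^{\sum Z_i}\le\operatorname{tr}\exp(\sum\log\mathbb Ee^{Z_i})$.

We also use the following identity. If $H\succ0$, $H+\Lambda\succ0$ and $G=(H+\Lambda)^{-1}$, then
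$$H^{-1}=G+G\Lambda G+G\Lambda H^{-1}\Lambda G\succeq G+G\Lambda G. \tag{3}$$

## 3. Proof of Theorem 3

### Reductions

By Markov's inequality, $\mathbb P(M\le U)\ge1/2$. The events $\{\|W_i\|>U\ge\max_{j\ne i}\|W_j\|\}$ are disjoint, so independence gives $\sum\mathbb E\|W_i-\bar W_i\|\le2\mathbb EM$. By symmetrization,
$$\mathbb E\Big\|\sum(W_i-\mathbb EW_i)\Big\|\le2U+2\,\mathbb E\Big\|\sum\eta_i\bar W_i\Big\|. \tag{4}$$

Choose $J_1,\dots,J_n$ independently and uniformly in $\{1,\dots,n\}$. Given these indices, let $Z_1,\dots,Z_n$ be independent, with $Z_l$ distributed as $\eta_{J_l}\bar W_{J_l}$. The $Z_l$ are i.i.d., symmetrically distributed, and have the same parameters $L,U,V,\tau$. Put $S=\sum Z_l$.

Given the indices, Jensen's inequality lets us discard repeated ones. Each index appears with probability at least $1/2$, so a second application of Jensen's inequality gives
$$\mathbb E\Big\|\sum\eta_i\bar W_i\Big\|\le2\,\mathbb E\|S\|.$$

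Set $k=\lceil5/(2\varepsilon)\rceil$ and $K=200(rL)^{1/k}$. Since $K^{5/2}\le C(rL)^\varepsilon$, it suffices to prove
$$\mathbb E\|S\|\le19\max\big\{2\sqrt k\,\sigma,\ 16kU,\ \sqrt{6kLK^5}\,\tau\big\}.$$
Rescale so that this maximum equals $1$, and put $\Lambda=4k\,\mathbb EZ_1^2$. Then
$$n\Lambda\preceq I,\qquad n\operatorname{tr}\Lambda\le r,\qquad U\le\frac1{16k},\qquad \tau^2\le\frac1{6kLK^5}. \tag{5}$$

### The process

Let $P_i$ be the orthogonal projection onto the range of $Z_i$. Starting from $H_0=R_0=I$, define
$$\chi_i=\mathbf 1\{\|P_iR_{i-1}P_i\|\le2\},\qquad H_i=H_{i-1}+\Lambda-\chi_iZ_i,\qquad R_i=H_i^{-1}.$$
To see that this is well defined, suppose $H_{i-1}\succ0$ and put
$$G_i=(H_{i-1}+\Lambda)^{-1}\preceq R_{i-1},\qquad Y_i=\chi_iG_i^{1/2}Z_iG_i^{1/2}.$$
If $\chi_i=1$, then $\|P_iG_iP_i\|\le2$. Hence
$$\|Y_i\|\le\frac1{8k},\qquad Y_i^2\preceq2\chi_iG_i^{1/2}Z_i^2G_i^{1/2}. \tag{6}$$
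Thus $H_i\succ0$ and $R_i=G_i^{1/2}(I-Y_i)^{-1}G_i^{1/2}$. Changing the sign of $Z_i$ does not change $\chi_i$, so
$$\mathbb E_{i-1}\chi_iZ_i=0,\qquad \mathbb E_{i-1}Y_i=0.$$

### Step 1: a crude bound on the resolvent

Let $T$ be the first $i\le n$ with $\|R_i\|>K$, and let $T=\infty$ if there is none.

For $|x|\le1/(8k)$, Taylor's formula gives $(1-x)^{-k}\le1+kx+2k^2x^2$. By (F1) and (6),
$$\mathbb E_{i-1}\operatorname{tr}R_i^k\le\mathbb E_{i-1}\operatorname{tr}\big(G_i^k(I-Y_i)^{-k}\big)\le\operatorname{tr}G_i^k+k\operatorname{tr}(G_i^{k+1}\Lambda)\le\operatorname{tr}R_{i-1}^k.$$
The last step is the tangent inequality for the convex function $H\mapsto\operatorname{tr}H^{-k}$ at $H_{i-1}+\Lambda$.

Define
$$\Phi_i=\operatorname{tr}\big(R_i^k-I+k(H_i-I)\big).$$
Then $\Phi_0=0$ and $\mathbb E_{i-1}\Phi_i\le\Phi_{i-1}+k\operatorname{tr}\Lambda$, so $\mathbb E\Phi_{T\wedge n}\le kr$. The function $x^{-k}-1+k(x-1)$ is nonnegative for $x>0$. Hence $\Phi_i\ge0$, and on $\{T\le n\}$ we have $\Phi_T\ge K^k-1-k\ge198kr$. Therefore
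$$\mathbb P(T\le n)\le1/198. \tag{7}$$

### Step 2: a constant bound on a fixed subspace

We claim that for every deterministic orthogonal projection $P$ of rank at most $L$,
$$\mathbb P\big(\|PR_iP\|>2\text{ for some }i\le T\wedge n\big)\le\frac1{200r}. \tag{8}$$

Put $F_i=\chi_i(Z_i+4Z_i^2)$. By (6) and the inequality $(1-x)^{-1}\le1+x+2x^2$ for $|x|\le1/2$, we have $R_i\preceq G_i+G_iF_iG_i$. Also $\mathbb E_{i-1}F_i\preceq\Lambda$. So (3) gives
$$R_i\preceq R_{i-1}+G_i(F_i-\mathbb E_{i-1}F_i)G_i. \tag{9}$$

Let $T_P$ be the minimum of $T\wedge n$ and the first $i$ with $\|PR_iP\|>2$. On the range of $P$, define
$$\xi_i=\mathbf 1\{i\le T_P\}\,PG_iF_iG_iP.$$
By (9), the event in (8) implies $\lambda_{\max}\big(\sum(\xi_i-\mathbb E_{i-1}\xi_i)\big)>1$.

For $i\le T_P$ we have $\|PG_iP\|\le2$ and $\|G_i\|\le K$. Since $F_i=P_iF_iP_i$ vanishes unless $\chi_i=1$,
$$\|\xi_i\|\le\|PG_i^{1/2}\|^2\,\|G_i^{1/2}P_i\|^2\,\|F_i\|\le8U\le\frac1{2k}.$$
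The centered increments therefore have norm at most $1/k$.

For vectors $u,v$ determined by the past, the definition of $\tau$ and the bound $U\le1/4$ give
$$\mathbb E_{i-1}|\langle F_iu,v\rangle|^2\le2\|u\|^2\|v\|^2\tau^2/n.$$
Expanding $\|\xi_iu\|^2$ in an orthonormal basis of the range of $P$, we get
$$\Big\|\sum\mathbb E_{i-1}\xi_i^2\Big\|\le2LK^4\tau^2\le\frac1{ekK}.$$
Centering can only decrease this quantity. Now (F2), with $t=1$ and $b=1/k$, bounds the probability in (8) by $LK^{-k}\le1/(200r)$.

### Step 3: the discarded summands

Let $D=\sum_{i\le T\wedge n}(1-\chi_i)Z_i$. This is a sum of martingale differences. The event $\{i\le T\}$ and the matrix $R_{i-1}$ are determined by $Z_1,\dots,Z_{i-1}$. We may therefore condition on $Z_i$ and apply (8) with $P=P_i$:
$$\mathbb E\operatorname{tr}D^2=\sum_i\mathbb E\big[\operatorname{tr}(Z_i^2)\,\mathbf 1\{i\le T,\ \chi_i=0\}\big]\le\frac{n\operatorname{tr}\mathbb EZ_1^2}{200r}\le\frac1{800}.$$

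On $\{T>n\}$ we have $0\prec H_n=I+n\Lambda-S+D$, so $S\preceq2I+D$. By (7), Markov's inequality and the symmetry of $S$,
$$\mathbb P(\|S\|>3)\le2\Big(\frac1{198}+\frac1{800}\Big)<\frac1{24}.$$
Now (F3) gives $\mathbb E\|S\|\le19$. ∎

## 4. Proofs of Theorems 4 and 1

We have $|\langle Wu,v\rangle|^2\le\langle|W|u,u\rangle\langle|W|v,v\rangle$ for self-adjoint $W$, and $\bar W_i^2\preceq U|\bar W_i|$. Hence the parameter $\tau$ of Theorem 3 satisfies
$$\tau^2\le2\sup_{\|v\|=1}\sum\mathbb E\langle|\bar W_i|v,v\rangle^2. \tag{10}$$

### Proof of Theorem 4

Put $\gamma=q-1$ and $r=r(A)$. Normalize so that
$$U:=2\mathbb EM+\|A\|r^{1-1/q}=1.$$
Then $\|A\|^q\le r^{-\gamma}$. Minkowski's inequality, applied to the diagonal entries of $|W_i|$, gives $\sum\mathbb E(\operatorname{tr}|W_i|)^q\le(\operatorname{tr}A)^q$. By Hölder's inequality,
$$\sum\mathbb E\big[(\operatorname{tr}|W_i|)^\gamma|W_i|\big]\preceq V:=(\operatorname{tr}A)^\gamma A,\qquad\|V\|\le1,\qquad r(V)=r. \tag{11}$$
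Since $\|\bar W_i\|\le\min(1,\operatorname{tr}|W_i|)\le(\operatorname{tr}|W_i|)^\gamma$, we obtain $\sum\mathbb E\bar W_i^2\preceq V$. By (10) and $\|\bar W_i\|\le1$,
$$\tau^2\le2\|A\|^q\le2r^{-\gamma}.$$
For summands of rank at most one, Theorem 3 with $\varepsilon=\gamma/2$ finishes the proof.

In general, put $L=r^{\gamma/2}$ and split $\bar W_i=W_i'+W_i''$ spectrally, so that $W_i'$ keeps the eigenvalues of modulus greater than $\operatorname{tr}|W_i|/L$. Then $W_i'$ has rank at most $L$ and obeys the same bounds on $V$ and $\tau$. With $\varepsilon=\gamma/8$ we have $(rL)^\varepsilon\sqrt L\le r^{\gamma/2}$. So Theorem 3 gives
$$\mathbb E\Big\|\sum\eta_iW_i'\Big\|\le C/\gamma.$$

For the remainder, $\|W_i''\|\le\min(1,\operatorname{tr}|W_i|/L)$, and (11) gives $\sum\mathbb E(W_i'')^2\preceq L^{-\gamma}V$. Put $S''=\sum\eta_iW_i''$ and $\alpha=1+\gamma\log L$. Since $\cosh(\alpha x)\le1+e^\alpha x^2$ for $|x|\le1$, fact (F4) yields
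$$\mathbb E\operatorname{tr}\big(\cosh(\alpha S'')-I\big)\le\operatorname{tr}(e^{eV}-I)\le15r.$$
By Jensen's inequality,
$$\mathbb E\|S''\|\le\frac{\log(32r)}{1+\frac12\gamma^2\log r}\le\frac C{\gamma^2}.$$
Inserting both bounds into (4) completes the proof. ∎

### Proof of Theorem 1

For (a), apply the rank-one case of Theorem 4 with $W_i=X_iX_i^\top$, $q=p/2$ and $A=n^{2/p}\kappa^2\Sigma$.

For (b), normalize $\|\Sigma\|=1$ and note that $B,\kappa\ge1$. Apply Theorem 3 to the same $W_i$, with $L=1$, $U=2Br$, $V=nBr\,\Sigma$ and $\varepsilon=(p-2)/4$. By (10),
$$\tau^2\le2n\sup_{\|v\|=1}\mathbb E\langle X,v\rangle^4\le2n\kappa^p(Br)^{2-p/2}.$$
Thus $r^{2\varepsilon}\tau^2\le2n\kappa^pBr$, and the claim follows on dividing by $n$. ∎

## 5. A bound with sharp constants

**Proposition 5.** Suppose that $d=O(n)$, (UI) holds, and $\|X\|^2\le\rho n$ almost surely for a fixed $\rho$. For every fixed real $\theta$ with $\theta\rho<1$,
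$$\lambda_{\max}\left(\theta\hat\Sigma-\mathbb E\,\frac{\theta XX^\top}{1-\theta\|X\|^2/n}\right)\le1+o_P(1).$$

**Proof.** Choose $\delta_0\in(0,1)$ with $\theta(\rho+2\delta_0)<1$. Fix $0<\delta\le\delta_0$ and $K>2+\sup_n d/n$. In this proof, $C$ may depend on the data in the hypotheses and on $\delta_0$, but not on $n$, $\delta$ or $K$. We take $n$ large in terms of $\delta$ and $K$.

Write $x_i=X_i/\sqrt n$. By (UI), the marginals have bounded fourth moments. Minkowski's inequality then gives, for every deterministic symmetric $G$,
$$\mathbb E\|Gx_1\|^4\le C\big(\operatorname{tr}G^2/n\big)^2. \tag{12}$$

Starting from $H_0=R_0=I$, define
$$\chi_i=\mathbf 1\{\langle R_{i-1}x_i,x_i\rangle\le\|x_i\|^2+\delta\},\qquad F_i=\frac{\theta x_ix_i^\top}{1-\theta(\|x_i\|^2+2\delta)},$$
$$\Lambda_i=\mathbb E_{i-1}\chi_iF_i+\frac\delta nI,\qquad H_i=H_{i-1}+\Lambda_i-\theta\chi_ix_ix_i^\top,\qquad R_i=H_i^{-1}.$$
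Put $h_i=\operatorname{tr}R_i^2/n$, and let $T$ be the first $i\le n$ with $h_i>K$, or $\infty$ if there is none. We run the process only for $i\le T\wedge n$.

For these $i$, we have $\|\Lambda_i\|\le C/n$ and $\|R_{i-1}\|\le\sqrt{Kn}$. So if $H_{i-1}\succ0$, then
$$0\prec G_i:=(H_{i-1}+\Lambda_i)^{-1}\preceq(1+o(1))R_{i-1},$$
with a deterministic $o(1)$. In particular, $g_i:=\operatorname{tr}G_i^2/n\le2h_{i-1}\le2K$.

If $\chi_i=1$, then $\langle G_ix_i,x_i\rangle\le\|x_i\|^2+2\delta$. Hence $H_i\succ0$ in all cases. The function $a\mapsto\theta/(1-\theta a)$ is nondecreasing on $[0,\rho+2\delta]$ for either sign of $\theta$. The Sherman–Morrison formula therefore gives $R_i\preceq G_i+\chi_iG_iF_iG_i$. Together with (3), this yields
$$R_i\preceq R_{i-1}+\Delta_i-\frac\delta nG_i^2,\qquad\Delta_i=G_i(\chi_iF_i-\mathbb E_{i-1}\chi_iF_i)G_i. \tag{13}$$

**Step 1: the process rarely stops.** Taking traces in (13) and summing gives
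$$\mathbb E\sum_{i\le T\wedge n}g_i\le d/\delta. \tag{14}$$
Since $0\preceq R_i\preceq R_{i-1}+\Delta_i$, we have $\operatorname{tr}R_i^2\le\operatorname{tr}(R_{i-1}+\Delta_i)^2$. By (12),
$$\mathbb E_{i-1}h_i\le h_{i-1}+\frac1n\mathbb E_{i-1}\operatorname{tr}\Delta_i^2\le h_{i-1}+\frac{Cg_i^2}n.$$
By concavity of the logarithm and $g_i\le2h_{i-1}$,
$$\mathbb E_{i-1}\log(1+h_i)\le\log(1+h_{i-1})+Cg_i/n.$$
Summing and using (14), we get $\mathbb E\log(1+h_{T\wedge n})\le C/\delta$. Hence
$$\mathbb P(T\le n)\le\frac C{\delta\log K}. \tag{15}$$

**Step 2: a fixed vector.** For deterministic $u$ with $\|u\|^2\le\rho$, let
$$\pi(u)=\mathbb P\big(\langle R_iu,u\rangle>\|u\|^2+\delta\text{ for some }i\le T\wedge n\big).$$
Let $T_u$ be the minimum of $T\wedge n$ and the first such $i$. Put
$$w_i=\|G_iu\|^2/n,\qquad\zeta_i=\chi_i\langle F_iG_iu,G_iu\rangle.$$
By (13), the event defining $\pi(u)$ implies
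$$\sum_{i\le T_u}(\zeta_i-\mathbb E_{i-1}\zeta_i-\delta w_i)>\delta. \tag{16}$$
For $i\le T_u$ we have
$$w_i\le\frac{\|G_i\|\langle G_iu,u\rangle}n\le C\sqrt{K/n},\qquad|\zeta_i|\le Cw_i\langle X_i,v_i\rangle^2,$$
where $v_i$ is a unit vector determined by the past.

Set $b=\delta/8$. Since $w_i\to0$ uniformly, (UI) gives, for $i\le T_u$,
$$\mathbb P_{i-1}(\zeta_i>b)\le\omega_nw_i^2, \tag{17}$$
where $\omega_n\to0$ is deterministic and does not depend on $u$ or $i$.

For the smaller jumps, take $\alpha=2\delta^{-1}\log n$, so that $e^{\alpha b}=n^{1/4}$. Using $e^t\le1+t+t^2e^{\max(t,0)}$, we get for $i\le T_u$ and large $n$,
$$\log\mathbb E_{i-1}e^{\alpha(\zeta_i\wedge b)}\le\alpha\,\mathbb E_{i-1}\zeta_i+C\alpha^2n^{1/4}w_i^2\le\alpha(\mathbb E_{i-1}\zeta_i+\delta w_i).$$
The resulting exponential supermartingale shows that
$$\mathbb P\Big(\sum_{i\le T_u}(\zeta_i\wedge b-\mathbb E_{i-1}\zeta_i-\delta w_i)>\delta\Big)\le e^{-\alpha\delta}=n^{-2}.$$
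Combining this with (16) and (17),
$$\pi(u)\le n^{-2}+\frac{\omega_n}{n^2}\,\mathbb E\sum_{i\le T\wedge n}\|G_iu\|^4.$$
Integrate in $u$ against the law of $x_1$. By (12) and $g_i\le2K$,
$$\mathbb E\,\pi(x_1)\le n^{-2}+CK^2\omega_n/n=o(1/n).$$

**Step 3: nothing is discarded.** Conditioning on $x_j$, which is independent of the past, gives $\mathbb P(j\le T,\ \chi_j=0)\le\mathbb E\,\pi(x_1)$. So $N=\sum_{j\le T\wedge n}(1-\chi_j)$ satisfies $\mathbb EN\to0$. Since $\|F_j\|\le C$, the matrix
$$D=\sum_{j\le T\wedge n}\mathbb E_{j-1}(1-\chi_j)F_j$$
satisfies $\mathbb E\|D\|\le C\,\mathbb EN\to0$. On $\{T>n,\ N=0\}$,
$$0\prec H_n=(1+\delta)I+n\mathbb EF_1-D-\theta\hat\Sigma.$$
The matrix $n\mathbb EF_1$ differs in norm by at most $C\delta$ from the expectation in the proposition. By (15), the eigenvalue in the proposition thus exceeds $1+C\delta$ with probability at most $C/(\delta\log K)+o(1)$. Let $n\to\infty$, then $K\to\infty$, and finally $\delta\to0$. ∎

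## 6. Proof of Theorem 2

Let $\mu_y$ be the Marchenko–Pastur law. Its support is $[\lambda_-,\lambda_+]$, together with $0$ if $y>1$. Its Stieltjes transform $g(t)=\int(t+\lambda)^{-1}d\mu_y(\lambda)$ satisfies the classical equation
$$\frac1{g(t)}=t+\frac1{1+yg(t)}. \tag{18}$$
Solving the same equation for $-t>\lambda_+$ gives
$$\int\frac{d\mu_y(\lambda)}{\phi(\rho)-\lambda}=\frac1\rho\qquad(\rho>y+\sqrt y). \tag{19}$$

To match Proposition 5, we need the Marchenko–Pastur law in each fixed direction, without assuming that general quadratic forms concentrate.

**Lemma 6.** Suppose that $d/n\to y$, $\|\Sigma-I\|\to0$, $\sup_{\|v\|=1}\mathbb E\langle X,v\rangle^4\le\kappa^4$, and $\|X\|^2/d\to1$ in probability. Then for every bounded continuous $f$,
$$\sup_{\|u\|=1}\mathbb E\Big|\langle f(\hat\Sigma)u,u\rangle-\int f\,d\mu_y\Big|\to0.$$

**Proof.** Fix $t>\kappa\sqrt y$. Write $g=g(t)$, $x_i=X_i/\sqrt n$, and
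$$Q=(tI+\hat\Sigma)^{-1},\qquad Q_i=(tI+\hat\Sigma-x_ix_i^\top)^{-1},\qquad \bar Q=\mathbb EQ,\qquad \beta=\|\bar Q-gI\|.$$
For unit $u$,
$$0\le\langle(Q_i-Q)u,u\rangle\le\langle x_i,Q_iu\rangle^2,$$
and the right side has $L_2$ norm $O(1/n)$. Hence $\|\mathbb EQ_1-\bar Q\|\to0$. By the Efron–Stein inequality, both $\langle(Q-\bar Q)u,u\rangle$ and $\langle(Q_1-\bar Q)u,u\rangle$ are $O(n^{-1/2})$ in $L_2$, uniformly in $u$.

The vector $x_1$ is independent of $Q_1$, and $\|x_1\|^2\to y$ in probability. So $|\langle Q_1x_1,x_1\rangle-yg|\le y\beta+o_P(1)$. The bounded variable
$$\Theta=\frac1{1+\langle Q_1x_1,x_1\rangle}-\frac1{1+yg}$$
therefore satisfies $\|\Theta\|_{L_2}\le y\beta+o(1)$. By the Sherman–Morrison formula,
$$I-t\bar Q=\mathbb EQ\hat\Sigma=\frac{(\mathbb EQ_1)\Sigma}{1+yg}+\mathbb E\,\Theta Q_1X_1X_1^\top.$$
By Hölder's inequality, the last term has norm at most $\kappa^2\|\Theta\|_{L_2}/t$. Using (18),
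$$t\beta\le\frac\beta g=\Big\|I-\frac{\bar Q}g\Big\|\le\frac{\kappa^2y}t\,\beta+o(1).$$
Thus $\beta\to0$.

Consequently, for any sequence of unit vectors $u$, we have $\langle Qu,u\rangle\to g(t)$ in probability for all $t>\kappa\sqrt y$. By the continuity theorem for Stieltjes transforms, the spectral measure of $\hat\Sigma$ at $u$ converges weakly in probability to $\mu_y$. The sequence was arbitrary, so the lemma follows. ∎

We now prove Theorem 2. Applying Lemma 6 to functions supported near the edges gives
$$\lambda_{\max}(\hat\Sigma)\ge\lambda_+-o_P(1),\qquad\lambda_{\min}(\hat\Sigma)\le\lambda_-+o_P(1). \tag{20}$$

Fix $\rho>y$. Let $\tilde X_i=X_i\mathbf 1\{\|X_i\|^2\le\rho n\}$, and let $\tilde\Sigma\preceq\hat\Sigma$ be their sample covariance matrix. If $\theta\rho<1$, the scalar
$$\frac{\mathbf 1\{\|X\|^2\le\rho n\}}{1-\theta\|X\|^2/n}$$
is bounded and tends to $(1-\theta y)^{-1}$ in probability. By Cauchy–Schwarz and the fourth moment bound,
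$$\Big\|\mathbb E\,\frac{\tilde X_1\tilde X_1^\top}{1-\theta\|\tilde X_1\|^2/n}-\frac I{1-\theta y}\Big\|\to0.$$
The case $\theta=0$ shows that Lemma 6 applies to $\tilde\Sigma$. Proposition 5 gives
$$\lambda_{\max}(\theta\tilde\Sigma)\le1+\frac\theta{1-\theta y}+o_P(1). \tag{21}$$

**The smallest eigenvalue.** If $y<1$, take $\theta=1/(y-\sqrt y)<0$ in (21). This gives $\lambda_{\min}(\hat\Sigma)\ge\lambda_{\min}(\tilde\Sigma)\ge\lambda_--o_P(1)$. Together with (20), this proves (a).

**Upper bound on the largest eigenvalue.** Take $\theta=1/s$ with $s>\rho$ in (21). Then
$$\lambda_{\max}(\tilde\Sigma)\le s+\frac s{s-y}+o_P(1),\qquad\text{and}\qquad\inf_{s>\rho}\Big(s+\frac s{s-y}\Big)=\phi(\rho).$$
Since $\hat\Sigma=\tilde\Sigma$ on $\{m_n\le\rho\}$,
$$\mathbb P\big(m_n\le\rho,\ \lambda_{\max}(\hat\Sigma)>z\big)\to0\qquad\text{for every }z>\phi(\rho). \tag{22}$$

**Lower bound on the largest eigenvalue.** Let $\rho>y+\sqrt y$ and $\lambda_+<z<\phi(\rho)$. Put $f(\lambda)=(z-\min(\lambda,\lambda_+))^{-1}$. By (19), $\int f\,d\mu_y>1/\rho$.

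On $\{m_n>\rho\}$, let $u$ be the direction of the first sample with $\|X_i\|^2>\rho n$. Condition on the set of such indices and on all the $\tilde X_i$. This sample then has the law of $X$ given $\|X\|^2>\rho n$, whatever the conditioning data. So Lemma 6 gives
$$\mathbb E\,\mathbf 1\{m_n>\rho\}\Big|\langle f(\tilde\Sigma)u,u\rangle-\int f\,d\mu_y\Big|\to0.$$
If also $\lambda_{\max}(\hat\Sigma)<z$, then $\tilde\Sigma+\rho uu^\top\prec zI$, and hence
$$\langle f(\tilde\Sigma)u,u\rangle\le\langle(zI-\tilde\Sigma)^{-1}u,u\rangle<1/\rho.$$
It follows that
$$\mathbb P\big(m_n>\rho,\ \lambda_{\max}(\hat\Sigma)<z\big)\to0\qquad\text{for every }z<\phi(\rho). \tag{23}$$

The function $\phi$ is continuous and nondecreasing. If $m_n$ is bounded in probability, apply (22) and (23) on a fine finite grid of values of $\rho$, and use (20) for the lowest cell. This proves (b).

Finally, $m_n\le\lambda_{\max}(\hat\Sigma)$, so either condition in (c) makes $m_n$ bounded in probability. Since $\phi$ is strictly increasing on $[y+\sqrt y,\infty)$, part (c) follows from (b). ∎
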